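\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Ba{\mathbb B}
\def\n{\nabla}
\def\bn{\overline\nabla}
\def\a{\alpha}
\def\be{\beta}
\def\de{\delta}
\def\eps{\epsilon}
\def\cL{\mathcal L}
\def\cA{\mathcal A}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Space-like graphs and Blaschke--Santal\'o inequalities]
{Space-like graphs and the weighted Blaschke--Santal\'o inequality
for many bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{52A40, 53C50, 53E10}

\begin{abstract}
We consider odd space-like graphs in $\R^{m+n}_m$ carrying a
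log-concave weight. From the drift Laplacian of the $w$-function we
obtain a rigidity theorem for weighted self-shrinkers, and from this
a sharp comparison for the volume of pseudo-distance balls. As a
result, the Blaschke--Santal\'o inequality holds for any number of
symmetric convex bodies and every even log-concave measure. The unit
ball in this inequality can even be replaced by its intersection with
the Minkowski average of the bodies.
\end{abstract}
\maketitle

\section{Introduction}

Let $\R^{m+n}_m$ denote $\R^n\times\R^m$ with the metric
$\langle\,,\rangle=|dx|^2-|dy|^2$. A dot stands for the Euclidean
inner product and $D$ for the Euclidean derivative. We write $\Ba_r$
for the closed ball of radius $r$ about $0\in\R^n$, and $\Ba=\Ba_1$.
Our indices are
$$i,j,k,l=1,\cdots,n;\qquad \a,\be=1,\cdots,N,$$
where $N\ge2$. Repeated Latin indices are summed.

The graph $F(x)=(x,u(x))$ of a map $u:\R^n\to\R^m$ has the induced
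metric $g_{ij}=\de_{ij}-u_i\cdot u_j$. It is space-like if $g>0$. If
$u$ is only $1$-Lipschitz, then $g\ge0$ almost everywhere, and the
volume element $\sqrt{\det g}\,dx$ still makes sense. On a space-like
graph we have two basic functions,
$$w=\frac1{\sqrt{\det g}}\ge1,\qquad
z=\frac12\langle F,F\rangle=\frac12\left(|x|^2-|u|^2\right).$$
The first is the $w$-function of the Gauss map, and $2z$ is the
pseudo-distance from the origin. If $u$ is odd, then $|u|\le|x|$ and
$z\ge0$.

Liu and Xin \cite{L-X} showed that $\ln w$ is subharmonic for the
drift Laplacian of a space-like self-shrinker. They measured volume
by the pseudo-distance and obtained rigidity by integration. In this
paper we apply their method to a problem in convex geometry.

For a symmetric convex body $K=-K$ in $\R^n$ with polar body
$K^\circ$, the Blaschke--Santal\'o inequality reads
$|K||K^\circ|\le|\Ba|^2$. It has been extended in two directions.

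The first concerns the measure. By an even log-concave measure we
mean $d\mu=e^{-V}dx$, where $V:\R^n\to(-\infty,\infty]$ is even,
convex and lower semicontinuous. Cordero-Erausquin \cite{C} asked
whether
\begin{equation}\label{CE}
\mu(K)\,\mu(K^\circ)\le\mu(\Ba)^2
\end{equation}
for all such $\mu$. Special classes of measures were treated in
\cite{C,Kl,F-M,F-M-Z,M-Y}. The general case was proved very recently
in \cite{W} by means of hyperbolic contractions.

The second concerns the number of bodies. Polarity is replaced by the
condition
\begin{equation}\label{pol}
\sum_{\a<\be}x_\a\cdot x_\be\le\binom N2\qquad
\text{for all } x_1\in K_1,\cdots,x_N\in K_N.
\end{equation}
A conjecture of Kolesnikov and Werner \cite{K-W}, in the equivalent
form given by Kalantzopoulos and Saroglou \cite{K-S}, says that
(\ref{pol}) implies $\prod|K_\a|\le|\Ba|^N$ for symmetric bodies.
Nakamura and Tsuji \cite{N-T} proved the Gaussian case of its
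functional version. Chen, Li, Xi and Xu \cite{C-L-X-X} then proved
the whole conjecture by optimal transport.

This leaves the question of Cordero-Erausquin for many bodies: does
(\ref{pol}) imply $\prod\mu(K_\a)\le\mu(\Ba)^N$? To our knowledge it
has been open for every $N\ge3$. One cannot simply apply (\ref{CE})
to pairs, since (\ref{pol}) does not force $K_\be\subset K_\a^\circ$.

We shall work with a more general polarity. Call a symmetric matrix
$(a_{\a\be})$ \emph{Lorentzian} if its entries are nonnegative with
sum $1$, and it has one positive and $N-1$ negative eigenvalues. For
$\xi=(x_1,\cdots,x_N)\in(\R^n)^N$ put
$$c_\a=\sum_\be a_{\a\be}>0,\qquad \bar\xi=\sum_\a c_\a x_\a,\qquad
Q(\xi)=\sum_{\a,\be}a_{\a\be}\,x_\a\cdot x_\be.$$
The main example is
\begin{equation}\label{model}
a_{\a\be}=\frac{1-\de_{\a\be}}{N(N-1)},\qquad c_\a=\frac1N,
\end{equation}
for which (\ref{pol}) means $Q\le1$.

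The form $Q$ makes $(\R^n)^N$ a pseudo-Euclidean space. In \S2 we
show that an optimal coupling of $N$ even densities lies on an odd
$1$-Lipschitz graph, whose weighted volume bounds the product of the
masses. Critical points of the weighted volume are space-like
self-shrinkers with an additional drift. In \S3 we compute the drift
Laplacian of $\ln w$ and prove that they are flat, see Theorem
\ref{rig}. In \S4 we deform a given graph to a critical one while
increasing its volume. This gives the estimate on which the paper
rests (Theorem \ref{vol}): if $u$ is odd and $1$-Lipschitz and
$K\subset\R^n$ is symmetric and convex, then
\begin{equation}\label{ball}
\int_{K\cap\{|x|^2-|u|^2\le r^2\}}\sqrt{\det g}\;dx\le|K\cap\Ba_r|
\qquad\text{for all } r>0.
\end{equation}

In \S5 we combine these facts and answer the question, in the
following stronger form.

\begin{thm}\label{T1}
Let $\mu$ be an even log-concave measure on $\R^n$, and let
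$K_1,\cdots,K_N$ be symmetric convex bodies satisfying (\ref{pol}).
Then
\begin{equation}\label{main}
\prod_{\a=1}^N\mu(K_\a)\le
\mu\Big(\Ba\cap\frac{K_1+\cdots+K_N}N\Big)^N\le\mu(\Ba)^N.
\end{equation}
If $V$ is finite and strictly convex, the first inequality is an
equality exactly when $K_1=\cdots=K_N$.
\end{thm}

We say that $h:\R^n\to[0,\infty)$ is \emph{unimodal} if all the sets
$\{h>\tau\}$ are symmetric and convex.

\begin{thm}\label{T2}
Let $(a_{\a\be})$ be Lorentzian, $\rho:[0,\infty)\to[0,\infty)$
nonincreasing, and $h$ unimodal. Let $f_1,\cdots,f_N\ge0$ be even
integrable Borel functions on $\R^n$ such that
\begin{equation}\label{hyp}
\prod_\a f_\a(x_\a)^{c_\a}\le\rho(Q(\xi))\,h(\bar\xi)\qquad
\text{whenever } Q(\xi)\ge0.
\end{equation}
Then
\begin{equation}\label{fun}
\prod_\a\Big(\int_{\R^n}f_\a\Big)^{c_\a}\le
\int_{\R^n}\rho(|x|^2)\,h(x)\,dx.
\end{equation}
\end{thm}

\begin{rem}
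The bound by $\mu(\Ba)^N$ is attained when every $K_\a$ is $\Ba$. It
is the theorem of \cite{W} for $N=2$, and that of \cite{C-L-X-X} for
Lebesgue measure. We claim no priority for these two cases, and our
proof uses neither. The first inequality in (\ref{main}) appears to
be new even for two bodies and Lebesgue measure, where it says
$$|K|\,|L|\le\Big|\Ba\cap\frac{K+L}2\Big|^2\qquad
\text{if } L\subset K^\circ.$$
The Blaschke--Santal\'o and Brunn--Minkowski inequalities give this
bound for each of the two intersected sets separately. Inequality
(\ref{CE}) gives it with the larger set $\mathrm{conv}(K\cup L)$ in
place of $(K+L)/2$. Likewise, Theorem \ref{T2} with $\rho\equiv1$ is
a case of the Pr\'ekopa--Leindler inequality, and with $h\equiv1$ and
(\ref{model}) it is the Kolesnikov--Werner inequality.
\end{rem}

\begin{rem}
The space-like nature of optimal couplings is known from the work of
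Kim, McCann and Warren \cite{K-M-W}, and of Pass \cite{P1} for
several marginals. The reduction in \S2, by transport and a
determinant inequality, is of the same kind as the one in
\cite{C-L-X-X}. What we claim as new in (\ref{ball}) is the presence
of the set $K$. The linearization of Theorem \ref{vol} at $u=0$ is
the weighted Poincar\'e inequality for odd functions of
Cordero-Erausquin and Rotem \cite{C-R}. The multiplier $\eta$ in \S3
is modelled on the weight which Xia and Xiong \cite{X-X} used for the
first Steklov eigenvalue.
\end{rem}

\section{Geometry of optimal couplings}

Fix a Lorentzian matrix. As a quadratic form on $\R^N$ it takes the
value $1$ at $(1,\cdots,1)$. Hence it is negative definite on the
orthogonal complement of this vector with respect to the form, which
is $\{\lambda:\sum c_\a\lambda_\a=0\}$. Put $m=(N-1)n$. It follows
that there is a linear map $L:(\R^n)^N\to\R^m$ such that
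$\xi\mapsto(\bar\xi,L\xi)$ is an isomorphism onto $\R^{m+n}_m$ and
$$Q(\xi)=|\bar\xi|^2-|L\xi|^2.$$
Given $u:\R^n\to\R^m$, let $T(x)=(T_1(x),\cdots,T_N(x))$ be the point
corresponding to $(x,u(x))$. Thus
\begin{equation}\label{T}
\sum_\a c_\a T_\a(x)=x,\qquad Q(T(x))=|x|^2-|u(x)|^2.
\end{equation}

\begin{lem}\label{det}
Let $R_\a$ be symmetric $n\times n$ matrices with
$\sum_\a x_\a\cdot R_\a x_\a\ge Q(\xi)$ for all $\xi$. For any
$n\times n$ matrices $A_\a$, the matrix $G=\sum_\a A_\a^TR_\a A_\a$
satisfies
$$\det G\ge\prod_\a|\det A_\a|^{2c_\a}.$$
\end{lem}

\begin{proof}
We have $R_\a\ge a_{\a\a}I\ge0$, so $G\ge0$. Let $\det P=1$ and
$S_\a=(A_\a PP^TA_\a^T)^{1/2}$. Apply the hypothesis to
$x_\a=S_\a e_i$, where $\{e_i\}$ is the standard basis, and sum over
$i$. Using the arithmetic-geometric mean inequality twice, we get
\begin{align*}
\tr(P^TGP)&=\sum_\a\tr(S_\a R_\a S_\a)
\ge\sum_{\a,\be}a_{\a\be}\tr(S_\a S_\be)\\
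&\ge n\sum_{\a,\be}a_{\a\be}(\det S_\a\det S_\be)^{1/n}
\ge n\prod_\a|\det A_\a|^{2c_\a/n}.
\end{align*}
The infimum of the left side over $P$ is $n(\det G)^{1/n}$.
\end{proof}

We use Kantorovich duality in the following form (see \cite{Ke} and
\cite[\S2]{P2}). Let $\nu_1,\cdots,\nu_N$ be probability measures on
a closed ball $\Omega$. Among the measures $\gamma$ on $\Omega^N$
with these marginals there is a maximizer of $\int Q\,d\gamma$.
Moreover, there are functions $\varphi_\a:\Omega\to\R$ with
\begin{equation}\label{conj}
\varphi_\a(x_\a)=\sup\Big\{Q(\xi)-\sum_{\be\ne\a}\varphi_\be(x_\be):\
x_\be\in\Omega\text{ for }\be\ne\a\Big\}
\end{equation}
such that $\sum\varphi_\a(x_\a)=Q(\xi)$ on the support of every
maximizer. By (\ref{conj}), $\sum\varphi_\a(x_\a)\ge Q(\xi)$ on
$\Omega^N$. Since $a_{\a\a}\ge0$, each $\varphi_\a$ is convex and
Lipschitz.

\begin{pro}\label{tran}
Let $f_\a\ge0$ be even Borel functions with bounded supports and
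$0<m_\a=\int f_\a<\infty$. There are an odd $1$-Lipschitz map
$u:\R^n\to\R^m$ and a probability density $p$ on $\R^n$ such that
each $T_\a$ pushes $p\,dx$ forward to $\nu_\a=f_\a\,dx/m_\a$, and
\begin{equation}\label{pt}
p\,\prod_\a m_\a^{c_\a}\le
\sqrt{\det g}\ \prod_\a f_\a(T_\a)^{c_\a}\qquad\text{a.e. on }\R^n.
\end{equation}
\end{pro}

\begin{proof}
Choose $\Omega$ centered at $0$ and containing all the supports in
its interior. Averaging a maximizer with its image under
$\xi\mapsto-\xi$, we obtain an even maximizer $\gamma$. If $\xi,\xi'$
belong to its support, the convexity of the $\varphi_\a$ gives
$$Q\Big(\frac{\xi+\xi'}2\Big)\le
\sum_\a\varphi_\a\Big(\frac{x_\a+x_\a'}2\Big)\le\frac{Q(\xi)+Q(\xi')}2,$$
that is, $Q(\xi-\xi')\ge0$. So the support is the graph of an odd
$1$-Lipschitz map over a compact symmetric set $S\subset\R^n$. Extend
this map to $\R^n$ by Kirszbraun's theorem, and let $u$ be the odd
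part of the extension.

Let $\sigma$ be the image of $\gamma$ under $\xi\mapsto\bar\xi$. The
Lipschitz map $T_\a$ pushes $\sigma$ forward to $\nu_\a$. Put
$A_\a=DT_\a$. For compact $W\subset\R^n$ the area formula gives
$$m_\a\sigma(W)\le\int_{T_\a(W)}f_\a\le
\int_Wf_\a(T_\a)\,|\det A_\a|\,dx.$$
Therefore $\sigma$ has a density $p$, and
\begin{equation}\label{jac}
m_\a\,p\le f_\a(T_\a)\,|\det A_\a|\qquad\text{a.e.}
\end{equation}

Now $\sigma$-almost every $x\in S$ is a density point of $S$ at which
$u$ is differentiable. As the $\nu_\a$ are absolutely continuous,
Alexandrov's theorem allows us to assume also that each $\varphi_\a$
has a second order Taylor expansion at $T_\a(x)$. Write its quadratic
term as $v\cdot R_\a v$. The nonnegative function $\sum\varphi_\a-Q$
vanishes at the interior point $T(x)$. So its linear term vanishes
there, and the $R_\a$ satisfy the hypothesis of Lemma \ref{det}.

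The same function vanishes at $T(x')$ for all $x'\in S$, and every
unit vector $v$ is a limit of $(x'-x)/|x'-x|$ with $x'\in S$,
$x'\to x$. Hence
$$\sum_\a A_\a v\cdot R_\a A_\a v=Q(A_1v,\cdots,A_Nv)=|v|^2-|Du\,v|^2.$$
This says $G=(g_{ij})$. Lemma \ref{det} and (\ref{jac}) now give
(\ref{pt}) almost everywhere on $\{p>0\}$. Elsewhere it is trivial.
\end{proof}

\section{Drift Laplacian of the $w$-function}

In this section and the next, $m$ is arbitrary. We call a pair
$(\psi,V)$ \emph{admissible} if there are positive constants
$\Lambda,\lambda,\eps$ such that
\begin{itemize}
\item $\psi\in C^\infty(\R)$, $\psi'\ge0$, $\psi''\ge0$, and
$\psi'=\Lambda$ near $+\infty$;
\item $V\in C^\infty(\R^n)$ is even, $D^2V\ge\eps I$, and
$DV=\lambda x$ outside a compact set.
\end{itemize}
Then $\psi'\le\Lambda$ and $x\cdot DV\ge\eps|x|^2$. On $\R^{m+n}_m$
consider the function
$$\Phi(x,y)=\psi\Big(\frac{|x|^2-|y|^2}2\Big)+V(x),\qquad
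\bn\Phi=(\psi'x+DV,\ \psi'y),$$
where the gradient is taken in the indefinite metric. On a smooth
space-like graph define
\begin{equation}\label{L}
\cL\phi=g^{ij}\phi_{ij}-(\psi'(z)x+DV)\cdot D\phi,\qquad
E=\cL u+\psi'(z)u.
\end{equation}
Let $\n$ and $\Delta$ be the gradient and the Laplacian of $g$, and
let $H=\Delta F$ be the mean curvature vector. We have $\cL=\Delta+Y$
for a tangent vector field $Y$, so
\begin{equation}\label{dec}
(0,E)=\cL F+\bn\Phi=H+\bn\Phi+Y.
\end{equation}
If $E=0$, the normal and tangential parts of (\ref{dec}) give
\begin{equation}\label{ss}
H=-(\bn\Phi)^\perp,\qquad \cL\phi=\dv_\Phi(\n\phi),
\end{equation}
where $\dv_\Phi Z=e^\Phi\dv(e^{-\Phi}Z)$. For $\psi=z/2$ and $V=0$
these would be the self-shrinker equation and the drift Laplacian of
\cite{L-X}.

Introduce the $\R^m$-valued function and the tangent vector field
$$q=u-x^iu_i,\qquad X=g^{kl}(q\cdot u_l)\,\partial_k.$$
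From $z_k=x^k-u\cdot u_k=g_{ki}x^i-q\cdot u_k$ we have
\begin{equation}\label{X}
X=x^i\partial_i-\n z,\qquad x\cdot Dz=2z+u\cdot q.
\end{equation}
Since $\langle X,x^i\partial_i\rangle=q\cdot(u-q)$, it follows that
\begin{equation}\label{Xz}
\langle X,\n z\rangle=u\cdot q-|q|^2-\langle X,X\rangle.
\end{equation}

\begin{pro}\label{drift}
Let $u(\cdot,t)$ be smooth and space-like with $u_t=E$. For a
constant $\theta$ put $\phi_\theta=|u|^2-\theta|x|^2$, and write
$|\n u|^2=g^{ij}u_i\cdot u_j$. Then
\begin{align}
(\partial_t-\cL)\phi_\theta&=2\theta n-2(1-\theta)|\n u|^2
+2\psi'\phi_\theta-2\theta\,x\cdot DV,\label{Lphi}\\
(\partial_t-\cL)\ln w&\le-n\eps\,(w^{2/n}-1)
+\psi''\langle X,\n z\rangle.\label{Lw}
\end{align}
\end{pro}

\begin{proof}
As $\tr g^{-1}=n+|\n u|^2$, we have
\begin{align*}
(\partial_t-\cL)|u|^2&=2\psi'|u|^2-2|\n u|^2,\\
\cL|x|^2&=2n+2|\n u|^2-2\psi'|x|^2-2x\cdot DV.
\end{align*}
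This gives (\ref{Lphi}).

Differentiating $u_t=E$ in $x^k$, we find
$$(\partial_t-\cL)u_k=(\partial_kg^{ij})u_{ij}-V_{kj}u_j+\psi''z_k\,q.$$
For any derivative $\partial$ we have
$\partial\ln w=g^{kl}u_l\cdot\partial u_k$. Thus
\begin{equation}\label{Lw2}
(\partial_t-\cL)\ln w=\mathcal I-g^{kl}V_{kj}\,u_j\cdot u_l
+\psi''\langle X,\n z\rangle,
\end{equation}
where
$$\mathcal I=g^{kl}(\partial_kg^{ij})\,u_{ij}\cdot u_l
-g^{ij}\partial_j(g^{kl}u_l)\cdot u_{ki}.$$
The expression $\mathcal I$ is invariant under linear changes of the
coordinates $x^i$, so we may compute it assuming $g_{ij}=\de_{ij}$ at
the given point. Put $C_{ijk}=u_{ij}\cdot u_k$. Then
$\partial_kg^{ij}=C_{ikj}+C_{jki}$, and
\begin{align*}
\mathcal I&=2\sum C_{ikl}C_{ilk}-\sum(C_{ikl}+C_{ilk})C_{ikl}
-\sum|u_{ik}|^2\\
&=-\frac12\sum(C_{ikl}-C_{ilk})^2-\sum|u_{ik}|^2\le0.
\end{align*}
In the original coordinates $g^{-1}\ge I$, and therefore
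$$g^{kl}V_{kj}\,u_j\cdot u_l=\tr\big(D^2V\,(g^{-1}-I)\big)
\ge\eps(\tr g^{-1}-n)\ge n\eps\,(w^{2/n}-1).$$
Substituting into (\ref{Lw2}) proves (\ref{Lw}).
\end{proof}

\begin{rem}
The inequality $\mathcal I\le0$ is the subharmonicity of $\ln w$
found in \cite[Proposition 3.1]{L-X}. The term with $\psi''$ does not
occur for self-shrinkers, and it has no sign. In the next proof a
function of the pseudo-distance is chosen to cancel it exactly.
\end{rem}

\begin{thm}\label{rig}
Let $(\psi,V)$ be admissible, and let $u:\R^n\to\R^m$ be a smooth odd
space-like solution of $E=0$. If $w$ and $D^2u$ are bounded, then
$u\equiv0$.
\end{thm}

\begin{proof}
By (\ref{Lphi}) with $\theta=1$,
$$\cL z=n-2\psi'z-x\cdot DV.$$
Since $w\sqrt{\det g}=1$, we also have
$$\dv_\Phi(w\,x^i\partial_i)=w\,(n-\psi'\,x\cdot Dz-x\cdot DV).$$
Together with (\ref{ss}) and (\ref{X}) these give
\begin{equation}\label{dX}
\dv_\Phi(wX)=-\langle\n w,\n z\rangle-\psi'w\;u\cdot q.
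\end{equation}
From (\ref{Lw}),
\begin{equation}\label{Lw3}
\cL w\ge w\,\cL\ln w\ge n\eps\,w(w^{2/n}-1)-\psi''w\langle X,\n z\rangle.
\end{equation}

Define
$$\eta(s)=e^{\psi(s)}\int_s^\infty e^{-\psi(\tau)}d\tau
=\int_0^\infty e^{\psi(s)-\psi(s+\tau)}d\tau>0.$$
The second expression and the convexity of $\psi$ show that
$\eta'\le0$. The first gives
\begin{equation}\label{eta}
\eta'=\psi'\eta-1,\qquad \eta''=\psi'\eta'+\psi''\eta.
\end{equation}
Consider the vector field
$$Z=\eta(z)\n w+\eta'(z)\,wX.$$
By (\ref{dX}), (\ref{Lw3}), (\ref{eta}) and (\ref{Xz}), used in this
order,
\begin{align*}
\dv_\Phi Z&=\eta\,\cL w+\eta''w\langle X,\n z\rangle
-\psi'\eta'w\;u\cdot q\\
&\ge n\eps\,\eta w(w^{2/n}-1)
-\psi'\eta'w\big(u\cdot q-\langle X,\n z\rangle\big)\\
&\ge n\eps\,\eta w(w^{2/n}-1).
\end{align*}

The eigenvalues of $g$ lie in $[w^{-2},1]$, so $g$ is uniformly
equivalent to the Euclidean metric. Since $z\ge0$, we have
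$\eta(z)\le\eta(0)$ and $e^{-\Phi}\le Ce^{-\eps|x|^2/2}$. Also
$-1\le\eta'\le0$, and hence $|Z|\le C(1+|x|)$. Integrate over $\Ba_R$
against $e^{-\Phi}\sqrt{\det g}\,dx$ and let $R\to\infty$. The
boundary term tends to zero, so
$$\int_{\R^n}\eta(z)\,(w^{2/n}-1)\,e^{-\Phi}dx\le0.$$
Thus $w\equiv1$, which means $Du=0$. Being odd, $u$ vanishes.
\end{proof}

\section{Volume comparison}

We now follow the flow $u_t=E$. By (\ref{dec}) it is, up to
tangential motion, the space-like mean curvature flow with the
forcing term $(\bn\Phi)^\perp$.

Let $B_{ij}=(0,u_{ij})^\perp$ be the second fundamental form, and
$|B|^2=-g^{ij}g^{kl}\langle B_{ik},B_{jl}\rangle$. For $e\in\R^m$,
\begin{equation}\label{nor}
-\langle(0,e)^\perp,(0,e)^\perp\rangle
=|e|^2+g^{kl}(e\cdot u_k)(e\cdot u_l).
\end{equation}
So $|B|$ and $|D^2u|$ are comparable when $w$ is bounded. Denote by
$\de_W$ the first variation along a vector field $W$ on the graph. We
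need the known evolution inequality for space-like submanifolds of
$\R^{m+n}_m$ (see \cite{X,L-L}),
\begin{equation}\label{sim}
\de_H|B|^2\le\Delta|B|^2-\frac2m|B|^4.
\end{equation}
It is a pointwise consequence of the Simons identity.

\begin{pro}\label{flow}
Let $(\psi,V)$ be admissible, and let $u_0\in C_c^\infty(\R^n,\R^m)$
be odd and space-like. Then $u_t=E$, $u(\cdot,0)=u_0$, has a smooth
odd space-like solution on $\R^n\times[0,\infty)$, and $w$ and $D^2u$
are bounded on this whole set.
\end{pro}

\begin{proof}
\emph{Local existence.} With $\kappa=\Lambda+\lambda$ we have
\begin{gather*}
E=g^{ij}u_{ij}-\kappa x^iu_i+\Lambda u+b(x,u,Du),\\
b=(\psi'(z)-\Lambda)q-(V_i-\lambda x^i)u_i.
\end{gather*}
As long as $u$ is bounded, $b$ vanishes for large $|x|$. The map
$v(x,t)=u(e^{\kappa t}x,t)$ has to solve
$$v_t=e^{-2\kappa t}g^{ij}(e^{-\kappa t}Dv)\,v_{ij}+\Lambda v
+b(e^{\kappa t}x,v,e^{-\kappa t}Dv).$$
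This system has a scalar principal part. Where $t$, $v$ and $w$ are
bounded, it is uniformly parabolic and its coefficients are bounded
with all their derivatives. Linear Schauder theory
\cite[Chap.~IV]{L-S-U} and the contraction principle give a unique
solution on a maximal interval $[0,t_*)$ such that $w$, $v$ and all
derivatives of $v$ are bounded on $\R^n\times[0,t_1]$ for each
$t_1<t_*$. By uniqueness $u$ is odd, so $|u|\le|x|$.

Suppose that $t_*<\infty$ and that $u$, $w$, $D^2u$ stay bounded.
Then $v_t$ and $D^2v$ are bounded, so $Dv$ is uniformly H\"older
continuous in $(x,t)$ by interpolation. The Schauder estimates then
hold up to $t_*$, and the solution extends. It therefore suffices to
bound these three quantities.

\emph{Maximum principle.} Let $\phi$ be smooth and bounded above on
$\R^n\times[0,t_1]$. Suppose that $\phi(\cdot,0)\le C$, and that
$(\partial_t-\cL)\phi\le0$ wherever $\phi>C$. Then $\phi\le C$.
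Indeed, since $x\cdot(\psi'x+DV)\ge0$, the function
$\chi=e^{At}(1+|x|^2)$ satisfies $(\partial_t-\cL)\chi>0$ for large
$A$. So for $\de>0$ the maximum of $\phi-\de\chi$, which is attained,
cannot exceed $C$. In what follows the constants do not depend on
$t_1$.

\emph{The pseudo-distance.} Formula (\ref{Lphi}) with $\theta=0$
gives $|u|\le e^{\Lambda t}\sup|u_0|$. Next fix $\theta\in(0,1)$ so
close to $1$ that $\eps_1=\theta\eps-\Lambda(1-\theta)>0$. As
$\phi_\theta\le(1-\theta)|x|^2$, we get
$$(\partial_t-\cL)\phi_\theta\le2n-2\eps_1|x|^2.$$
The right side is negative where $\phi_\theta>n/\eps_1$. Hence
\begin{equation}\label{prop}
|u|^2\le\theta|x|^2+C_0,\qquad 2z\ge(1-\theta)|x|^2-C_0.
\end{equation}
So $z$ is proper, uniformly in time. In particular there is $R_0$
such that, for all $t$, we have $\psi''(z)=0$ and
$\bn\Phi\circ F=(\kappa x,\Lambda u)$ on $\{|x|\ge R_0\}$.

\emph{The $w$-function.} By (\ref{Xz}),
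$\langle X,\n z\rangle\le|u|^2/4\le|x|^2/4$. So (\ref{Lw}) gives
$$(\partial_t-\cL)\ln w\le-n\eps\,(w^{2/n}-1)+C_1,$$
and $w\le C_2$ by the maximum principle.

\emph{The second fundamental form.} Put $W=\bn\Phi\circ F$. The first
variation is linear in the variation field, and $\de_Y|B|^2=Y|B|^2$
for tangent $Y$. By (\ref{dec}) and (\ref{sim}),
$$(\partial_t-\cL)|B|^2\le-\frac2m|B|^4+\de_W|B|^2.$$
For a parametrized space-like immersion, $|B|^2$ is a quadratic form
in $D^2F$ whose coefficients are smooth functions of $DF$. Here $DF$
stays in a compact set of space-like linear maps, because $w\le C_2$.
Thus
$$\big|\de_W|B|^2\big|\le C\big(|D^2u|^2|DW|+|D^2u|\,|D^2W|\big).$$
Considering $|x|\le R_0$ and $|x|>R_0$ separately, we see that
$|DW|\le C$ and $|D^2W|\le C(1+|D^2u|)$. Therefore
$$(\partial_t-\cL)|B|^2\le-\frac2m|B|^4+C_3(1+|B|^2),$$
and $|B|^2\le C_4$ by the maximum principle. This bounds $D^2u$ and
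shows that $t_*=\infty$.
\end{proof}

For an odd $1$-Lipschitz map $u$ define the weighted volume
$$\cA(u)=\int_{\R^n}e^{-\psi(z)-V(x)}\sqrt{\det g}\;dx.$$
The integrand is at most $e^{-\psi(0)-V}$. So $\cA$ is bounded, and
$\cA(u^{(j)})\to\cA(u)$ whenever $u^{(j)}\to u$ and
$Du^{(j)}\to Du$ almost everywhere.

\begin{lem}\label{max}
If $(\psi,V)$ is admissible, then $\cA(u)\le\cA(0)$ for every odd
$1$-Lipschitz map $u$.
\end{lem}

\begin{proof}
First let $u_0$ and $u(t)$ be as in Proposition \ref{flow}. By
(\ref{dec}), $F_t=(0,E)$ has normal part $H+(\bn\Phi)^\perp$. The
first variation formula becomes
$$\partial_t\big(e^{-\Phi}\sqrt{\det g}\big)
=\big(\dv_\Phi F_t^{\top}-\langle F_t^\perp,F_t^\perp\rangle\big)
e^{-\Phi}\sqrt{\det g}.$$
Integrate over $\Ba_R\times[0,t]$. Since $|E|\le C(1+|x|)$, the
boundary term disappears as $R\to\infty$. By (\ref{nor}),
\begin{equation}\label{mon}
\cA(u(t))-\cA(u_0)\ge\int_0^t\!\!\int_{\R^n}|E|^2e^{-\Phi}
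\sqrt{\det g}\;dx\,d\tau.
\end{equation}
The left side is bounded. So there are times $t_j\to\infty$ with
$E(\cdot,t_j)\to0$ in $L^2_{loc}$.

On compact subsets of $\R^n$, the quantities $u,w,D^2u$ and $u_t$ are
bounded uniformly in time. By the interior Schauder estimates a
subsequence of $u(t_j)$ converges in $C^2_{loc}$. The limit is an odd
space-like solution of $E=0$ with bounded $w$ and $D^2u$, and it is
smooth by elliptic regularity. By Theorem \ref{rig} it is zero. Now
(\ref{mon}) gives $\cA(u_0)\le\lim\cA(u(t_j))=\cA(0)$.

For general $u$, consider the odd $1$-Lipschitz map
$$\pi_R(x)=\min\{|x|,(2R-|x|)_+\}\,\frac x{|x|},\qquad\pi_R(0)=0.$$
Then $u\circ\pi_R$ is odd, $1$-Lipschitz, compactly supported, and
equal to $u$ on $\Ba_R$. Mollify it with a radial kernel of width
$\de$ and multiply by $1-\de$. The first part applies to the result.
Let $\de\to0$ and then $R\to\infty$.
\end{proof}

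\begin{thm}\label{vol}
Let $u:\R^n\to\R^m$ be odd and $1$-Lipschitz. If
$\rho:[0,\infty)\to[0,\infty)$ is nonincreasing and $h$ is unimodal,
then
$$\int_{\R^n}\rho(|x|^2-|u|^2)\,h(x)\sqrt{\det g}\;dx\le
\int_{\R^n}\rho(|x|^2)\,h(x)\,dx.$$
\end{thm}

\begin{proof}
Fix $r>0$ and put $\Omega_r=\{|x|^2-|u|^2\le r^2\}$. Take a smooth
convex function $\psi_0$ which vanishes on $(-\infty,r^2/2]$, is
positive elsewhere, and is affine near $+\infty$. Apply Lemma
\ref{max} with $\psi=j\psi_0$ and let $j\to\infty$. By dominated
convergence,
\begin{equation}\label{sharp}
\int_{\Omega_r}e^{-V}\sqrt{\det g}\;dx\le\int_{\Ba_r}e^{-V}dx
\end{equation}
for every $V$ as in the definition of an admissible pair.

Let $K\ne\emptyset$ be symmetric and convex, and let
$U=j\,\mathrm{dist}(\cdot,K)$. With a radial mollifier $\zeta_\de$ of
width $\de$, set
$$V_\de=\de|x|^2+\zeta_\de*\max\{U,\ \de|x|^2-\de^{-1}\}.$$
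This function is smooth and even, and $D^2V_\de\ge2\de I$. Since $U$
grows at most linearly, $DV_\de=4\de x$ near infinity. Moreover
$V_\de\to U$ locally uniformly as $\de\to0$. By Fatou's lemma,
(\ref{sharp}) holds with $U$ in place of $V$. Letting $j\to\infty$ we
obtain (\ref{ball}), because $\partial K$ has measure zero.

By monotone limits in $r$, (\ref{ball}) gives the theorem when $h$ is
the indicator of $K$ and $\rho$ is the indicator of any interval in
$[0,\infty)$ containing $0$. The general case follows from Tonelli's
theorem and the formulas
$$\rho=\int_0^\infty1_{\{\rho>\tau\}}\,d\tau,\qquad
h=\int_0^\infty1_{\{h>\tau\}}\,d\tau.$$
\end{proof}

\section{Blaschke--Santal\'o inequalities}

It remains to put \S2 and \S4 together. We begin with Theorem
\ref{T2}.

\begin{thm}\label{T2b}
Let $(a_{\a\be})$ be Lorentzian, $\rho\ge0$ nonincreasing and $h$
unimodal. If even integrable Borel functions $f_\a\ge0$ satisfy
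(\ref{hyp}), then they satisfy (\ref{fun}).
\end{thm}

\begin{proof}
Restricting the $f_\a$ to a ball $\Ba_R$ preserves (\ref{hyp}). By
monotone convergence we may therefore assume that they have bounded
supports and positive integrals. Take $u$ and $p$ from Proposition
\ref{tran}. By (\ref{T}), $Q(T(x))=|x|^2-|u|^2\ge0$, so (\ref{hyp})
applies at $\xi=T(x)$. Almost everywhere,
\begin{equation}\label{chain}
p\prod_\a m_\a^{c_\a}\le\sqrt{\det g}\,\prod_\a f_\a(T_\a)^{c_\a}
\le\sqrt{\det g}\ \rho(|x|^2-|u|^2)\,h(x).
\end{equation}
Integrate, and use $\int p=1$ and Theorem \ref{vol}.
\end{proof}

Theorem \ref{T1} is the case (\ref{model}) of the following result.

\begin{thm}
Let $(a_{\a\be})$ be Lorentzian and let $d\mu=e^{-V}dx$ be an even
log-concave measure. If $K_\a$ are symmetric convex bodies with
$Q\le1$ on $K_1\times\cdots\times K_N$, then
$$\prod_\a\mu(K_\a)^{c_\a}\le\mu\Big(\Ba\cap\sum_\a c_\a K_\a\Big).$$
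If $V$ is finite and strictly convex, equality holds exactly when
$K_1=\cdots=K_N$.
\end{thm}

\begin{proof}
Put $K=\sum c_\a K_\a$ and
$$f_\a=e^{-V}1_{K_\a},\qquad\rho=1_{[0,1]},\qquad h=e^{-V}1_K.$$
Since $V$ is even and convex, $h$ is unimodal and (\ref{hyp}) holds.
Theorem \ref{T2b} gives the inequality.

Suppose that $V$ is finite and strictly convex and that equality
holds. Then both inequalities in (\ref{chain}) are equalities almost
everywhere. On $\{p>0\}$ all three terms are positive, and so
$$\sum_\a c_\a V(T_\a(x))=V(x)=V\Big(\sum_\a c_\a T_\a(x)\Big).$$
Strict convexity forces $T_1=\cdots=T_N$ almost everywhere on
$\{p>0\}$. Hence the measures $\nu_\a$ coincide, and so do their
supports $K_\a$. Conversely, if all $K_\a$ equal $K$, then
$|x|^2=Q(x,\cdots,x)\le1$ on $K$, and both sides equal $\mu(K)$.
\end{proof}

Applying Theorem \ref{T2b} with (\ref{model}) to the functions
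$f_\a e^{-V}$, with $h=e^{-V}$ and the profile
$s\mapsto\rho\big(\binom N2s\big)^{1/N}$, we get the
Kolesnikov--Werner inequality for log-concave measures.

\begin{cor}
Let $\mu$ be an even log-concave measure, and let
$\rho:\R\to[0,\infty)$ be nonincreasing. If even $\mu$-integrable
Borel functions $f_\a\ge0$ satisfy
$\prod_\a f_\a(x_\a)\le\rho\big(\sum_{\a<\be}x_\a\cdot x_\be\big)$
for all $x_1,\cdots,x_N$, then
$$\prod_\a\int_{\R^n}f_\a\,d\mu\le
\left(\int_{\R^n}\rho\Big(\binom N2|x|^2\Big)^{1/N}d\mu\right)^N.$$
\end{cor}

\begin{rem}
In contrast with the Pr\'ekopa--Leindler inequality, Theorem \ref{T2}
fails if $h$ is merely even. Take $n=1$, $N=2$ and (\ref{model}), with
$A_1=[-4,-3]\cup[3,4]$ and $A_2=[-\frac14,\frac14]$. Let $f_1,f_2,h$
be the indicators of $A_1$, $A_2$ and $(A_1+A_2)/2$, and let
$\rho=1_{[0,1]}$. Then (\ref{hyp}) holds, but the right side of
(\ref{fun}) is zero.
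\end{rem}

\end{document}
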